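\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\Qbar}{{\overline\Q}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hc}{h_{\mathrm{crit}}}
\newcommand{\ddc}{\mathrm{dd}^c}

\begin{document}

\title[An explicit dynamical Bogomolov theorem]{An explicit dynamical Bogomolov theorem for curves under polynomial actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let polynomials $f_1,\dots,f_m\in\Qbar[X]$ of degree $d$ act coordinatewise on $\A^m$. We show that, apart from the necessary exceptions, a curve of degree $\Delta$ has at most $(d\Delta)^{500}$ points of canonical height at most $(d\Delta)^{-160}$. The height threshold grows linearly with the critical heights of the $f_i$. We also obtain an explicit Manin--Mumford bound over $\C$ and an explicit Bogomolov bound for subvarieties of any dimension.
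\end{abstract}

\maketitle

\section{Introduction}

The Bogomolov conjecture, settled by Ullmo \cite{Ullmo} and Zhang \cite{Zh98}, says that the only subvarieties of an abelian variety on which points of arbitrarily small N\'eron--Tate height are dense are the torsion cosets. Zhang \cite{Zh95} asked for the same statement for a polarized endomorphism, with preperiodic subvarieties in place of torsion cosets. That statement has to be amended in general \cite{GTZ}, but it is true for the maps
\[
\Phi(x_1,\dots,x_m)=(f_1(x_1),\dots,f_m(x_m)),
\]
where the $f_i$ are polynomials of the same degree $d\ge2$. For these maps the canonical height is $\hh_\Phi(x)=\sum_i\hh_{f_i}(x_i)$. Extending work of Baker and Hsia \cite{BH}, Ghioca and Tucker \cite{GT} treated the case of lines.

\begin{thm}[Ghioca--Tucker]\label{GT}
Suppose that $\Phi$ and a line $L\subset\A^m$ are defined over $\Qbar$. Unless $L$ is preperiodic, there is an $\epsilon>0$ for which only finitely many $x\in L(\Qbar)$ have $\hh_\Phi(x)\le\epsilon$.
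\end{thm}

We replace the line by an arbitrary curve and give explicit values for $\epsilon$ and for the number of points. Both are uniform in the maps and in the curve, and both are polynomial in the degrees.

Call a polynomial \emph{exceptional} if it is conjugate to $X^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. If all the $f_i$ are exceptional, there is a map $\pi=(\pi_1,\dots,\pi_m):\Gm^m\to\A^m$ with $1\le\deg\pi_i\le2$ and $f_i(\pi_i(z))=\pi_i(z^d)$. In that case, and only then, we call a curve \emph{toric} if it is the closure of the image under $\pi$ of a translate of a one-dimensional subtorus. The \emph{critical height} $\hc(f)$ is the sum of $\hh_f(c)$ over the $d-1$ zeros $c$ of $f'$.

\begin{thm}\label{main}
Let $f_1,\dots,f_m\in\Qbar[X]$ have degree $d\ge2$. Let $C\subset\A^m$ be an irreducible curve over $\Qbar$, of degree at most $\Delta$, on which no coordinate is constant. If $C$ is neither $\Phi$-preperiodic nor toric, then
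\[
\#\left\{x\in C(\Qbar)\;\Big|\;\hh_\Phi(x)\le\frac{1+\max_i\hc(f_i)}{(d\Delta)^{160}}\right\}\le(d\Delta)^{500}.
\]
\end{thm}

The theorem and its proof have the following consequences.

\begin{cor}\label{MM}
Let $f_1,\dots,f_m\in\C[X]$ have degree $d\ge2$. An irreducible complex curve in $\A^m$ of degree at most $\Delta$ that contains more than $(d\Delta)^{500}$ preperiodic points of $\Phi$ is preperiodic.
\end{cor}

\begin{cor}\label{subvar}
Let $f_1,\dots,f_m\in\Qbar[X]$ have degree $d\ge2$, with at most one of them exceptional. Let $V\subset\A^m$ be an irreducible subvariety over $\Qbar$, of degree at most $\Delta$, on which no coordinate is constant. If $V$ is not preperiodic, then the points $x\in V(\Qbar)$ with $\hh_\Phi(x)\le m^{-1}(d\Delta)^{-160}$ are not Zariski dense in $V$.
\end{cor}

The qualitative statements are due to Ghioca, Nguyen and Ye \cite{GNY1,GNY2} and Mavraki, Schmidt and Wilms \cite{MSW}. DeMarco, Krieger and Ye \cite{DKY} found explicit uniform bounds for the diagonal and two polynomials $X^2+c$, and Mavraki and Schmidt \cite{MS} proved uniformity in one-parameter families. The closest results are those of Gong and Yap \cite{GY}, for the diagonal and two arbitrary polynomials, and of Ji and Yap \cite{JY} and DeMarco and Mavraki \cite{DM}, for subvarieties of $(\bP^1)^m$ and rational maps. These three papers show that constants depending only on the degrees and on $m$ exist. Their proofs use degeneration along ultrafilters or bigness of adelic line bundles, and they give no values or rates of growth. What is new here is that, for polynomials, the constants are effective and polynomial in $d$ and $\Delta$ together.

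As in \cite{DKY,GY}, we bound the height of the curve from below by adding up local estimates. Section~\ref{symm} shows that a curve which is neither preperiodic nor toric cannot be very close, at infinity, to a monomial relation between B\"ottcher coordinates. This produces a nonzero Laurent coefficient of bounded index. Section~\ref{level} bounds such a coefficient at every place, and Section~\ref{proof} applies the product formula.

\section{Preliminaries}\label{pre}

\noindent{\bf Heights.} We work over a number field $K$ containing the algebraic numbers under discussion. Its absolute values $|\cdot|_v$ extend the usual ones on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. We write $h$ for the Weil height and $\hh_f=\lim d^{-r}h\circ f^r$, where $f^r$ is the $r$-th iterate. Put $\kappa_v=1$ and $\tau_v=0$ if $v$ is archimedean. Otherwise put $\kappa_v=0$ and $\tau_v=\max_{1\le i\le d}\log|i|_v^{-1}$. Then
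\[
\sum_vn_v\kappa_v=1,\qquad\sum_vn_v\tau_v=\log\operatorname{lcm}(1,\dots,d)\le2d.
\]
All our statements are invariant under affine changes of the individual coordinates, so \emph{we take the $f_i$ to be monic}. We are still free to conjugate them by translations. We set $T=d\Delta\ge2$, and $x^+=\max\{x,0\}$.

\medskip
\noindent{\bf Green functions.} Fix $v$. We work on $\C$ if $v$ is archimedean and on the Berkovich affine line over $\C_v$ otherwise; see \cite{BR} for the potential theory. The Laplacian is normalized so that $\ddc\log|z-\alpha|$ is the unit mass at $\alpha$. The Green function $G=G_{f,v}=\lim d^{-r}\log^+|f^r|$ is continuous and subharmonic. It satisfies $G\circ f=dG$, it equals $\log|z|+o(1)$ at infinity, and $\hh_f=\sum_vn_vG_{f,v}$. For $t\ge0$ let
\[
U_t=\{G\le t\},\qquad\mu_t=\ddc\max\{G,t\},\qquad\mu=\mu_f=\mu_0 .
\]
Then $\mu_t$ is a probability measure on $\{G=t\}$, we have $f^*\mu_{dt}=d\cdot\mu_t$, and
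\begin{equation}\label{pot}
\int\log|z-\alpha|\,d\mu_t(z)=\max\{G(\alpha),t\}.
\end{equation}

For $t>0$ the set $U_t$ has a finite number $N(t)$ of connected components, which we call \emph{pieces of level $t$}. At a finite place they are closed discs. Every piece meets $U_0$, so $N$ is nonincreasing. The map $f$ sends each piece of level $t$ onto a piece of level $dt$.

Let $0\le s<t$ and let $B$ be a union of pieces of level $t$. The function equal to $t-\max\{G,s\}$ on $B$ and to $0$ elsewhere is continuous, and its Laplacian is $(\mu_t-\mu_s)|_B$. Hence $\mu_t(B)=\mu_s(B)=\mu(B)$, and every subharmonic function $u$ satisfies
\begin{equation}\label{jensen}
\int_Bu\,d\mu_t-\int_Bu\,d\mu_s=\int_B\bigl(t-\max\{G,s\}\bigr)\,\ddc u .
\end{equation}

\begin{lemma}\label{mono}
Let $\Xi$ be bounded above near infinity. Suppose that $\Xi+\log|S|+cG$ is subharmonic, where $S$ is a monic polynomial and $c\ge0$. Then
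$\int\Xi\,d\mu_t+\sum_{S(\alpha)=0}(G(\alpha)-t)^+$
is a nonincreasing function of $t\ge0$.
\end{lemma}

\begin{proof}
The Laplacian of $u=\Xi+\log|S|+cG$ has mass at most $\deg S+c$. Apply \eqref{jensen} with $B=U_t$, and use \eqref{pot}.
\end{proof}

Here and below, zeros and poles are counted with multiplicity. Define
\[
\rho_v(f)=\inf\{t>0\mid N(t)=1\},\qquad\rho(f)=\sum_vn_v\rho_v(f).
\]
Almost all terms of the sum vanish, and $\rho(X^d)=0$. The set $U_{\rho_v}$ is connected and has capacity $e^{\rho_v}$, so its diameter is at most $4^{\kappa_v}e^{\rho_v}$.

Suppose that $f(0)=0$. At a finite place, $U_t$ is then the disc $|z|\le e^t$ for every $t\ge\rho_v$. At an archimedean place, \eqref{pot} gives
\begin{equation}\label{size}
|z|-4e^{\rho_v}\le e^{G(z)}\le|z|+4e^{\rho_v}.
\end{equation}
In both cases
\begin{equation}\label{compare}
\bigl|G(z)-\log^+|z|\bigr|\le\rho_v+2\kappa_v .
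\end{equation}

\medskip
\noindent{\bf Heights of curves.} For a nonzero $F\in K[x_1,\dots,x_m]$ put
\[
h_v(F)=\int\log|F|_v\,d\mu_{f_1}\cdots d\mu_{f_m},\qquad\hh_\Phi(F)=\sum_vn_vh_v(F).
\]
At a finite place $|F|_v$ is evaluated on the tensor product of the seminorms. This is the Mahler formula for the canonical height of the divisor of $F$ (see \cite{CLT}). It is additive in $F$ and unchanged by scalars. When all $f_i=X^d$ we denote it by $h(F)$.

From now on a \emph{plane curve} is an irreducible curve $C=\{F(x,y)=0\}$ on which neither coordinate is constant. Its \emph{size} is $\max\{\deg_xF,\deg_yF\}$. In the plane we write $\Phi=(f,g)$ and $\hh_\Phi(C)=\hh_\Phi(F)$. If $C\to\Phi^r(C)$ has degree $e$, then taking the norm of $F$ under $\Phi^r$ gives
\begin{equation}\label{push}
\operatorname{size}\Phi^r(C)=\frac{d^r}{e}\operatorname{size}C,\qquad\hh_\Phi(\Phi^r(C))=\frac{d^{2r}}e\,\hh_\Phi(C).
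\end{equation}

Scale $F$ so that $F=A(x)\prod_{i=1}^n(y-y_i(x))$ with $A$ a monic polynomial. By \eqref{pot},
\begin{equation}\label{Mdef}
M_v(x):=\int\log|F(x,y)|\,d\mu_g(y)=\log|A(x)|+\sum_iG_g(y_i(x)),
\end{equation}
\begin{equation}\label{local}
h_v(F)=\int M_v\,d\mu_f=\sum_{A(\alpha)=0}G_f(\alpha)+\int\sum_iG_g(y_i)\,d\mu_f\ \ge0 .
\end{equation}
The same computation shows that $\hh_\Phi$ is nonnegative on all nonzero polynomials in one or two variables.

For integers $a\ge1$ and $b\ge0$, the function
\begin{equation}\label{subh}
a\log|A|+\sum_i\max\{aG_g(y_i),\,bG_f\}
\end{equation}
is continuous and subharmonic. Indeed, consider
\[
A(x)^{ad^r}\prod_i\bigl(S_1\,g^r(y_i)^a+S_2\,f^r(x)^b+S_3\bigr)
\]
as a polynomial in $S_1,S_2,S_3$. Its coefficients are polynomials in $x$ with no common zero. By the lemmas of Gauss and Gelfond, $d^{-r}$ times the logarithm of the largest of their absolute values converges uniformly to \eqref{subh}. The case $a=1$, $b=0$ shows that the functions $M_v$ define a semipositive adelic metric on $\mathcal O_{\bP^1}(\deg_xF)$.

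\begin{remark}
Toric curves must be excluded from Theorem~\ref{main}. For $\Phi=(X^d,X^d)$, the line $y=\lambda x$ has infinitely many points of height $h(\lambda)$, which can be positive and arbitrarily small.

Powers of the degrees are also unavoidable. For $\Phi=(X^d,X^d+1)$, the diagonal is not preperiodic, and the roots of unity give infinitely many points on it of height less than $2/d$. A component of its preimage under $\Phi^r$ has degree at most $\Delta=d^r$ and infinitely many points of height less than $2/(d\Delta)$. Moreover, Doyle and Hyde \cite{DH} found, for infinitely many $d$, non-preperiodic lines with more than $d^2$ preperiodic points.
\end{remark}

\section{Approximate symmetries of the Julia set}\label{symm}

This section is algebraic, and the ground field is $\C$. The B\"ottcher coordinate of $f$ is the series $\phi_f=z+a_0+a_1z^{-1}+\cdots$ with $\phi_f\circ f=\phi_f^d$. Let $\psi_f$ be its compositional inverse. If $f$ is exceptional, then $\psi_f=z+\alpha+\beta z^{-1}$, and this is the map $\pi_i$ of the introduction.

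\begin{defi}
A \emph{branch} of a plane curve $C$ is a point of its smooth projective model at which both $x$ and $y$ have poles. Let $a$ and $b$ be their orders, and choose a formal uniformizer $1/t$ with $\phi_f(x)=t^a$. Write
\[
\phi_g(y)=\lambda t^b\,(1+\beta t^{-k}+\cdots),\qquad\beta\ne0,
\]
with $k=\infty$ if $\phi_g(y)=\lambda t^b$. We say that the branch has \emph{type} $(a,b,\lambda)$ and \emph{contact} $k$. Put
\[
k_1=8d^8\Delta^{15}.
\]
A plane curve of size at most $\Delta$ is \emph{special} if it is toric or has a branch of contact greater than $k_1$.
\end{defi}

The contact is the order to which $\phi_g(y)^a/\phi_f(x)^b$ is constant. So it does not change if we exchange the two coordinates or translate them. Exact algebraic relations between B\"ottcher coordinates were studied by Nguyen \cite{Ng}. We need the following statement about approximate ones.

\begin{prop}\label{special}
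If $f$ and $g$ are both exceptional, then every special curve is toric. Otherwise there are only finitely many special curves of size at most $\Delta$, and each is preperiodic, with at most $k_1$ curves in its orbit.
\end{prop}

The proof rests on two lemmas. We write $\deg$ for the degree in $t$ on $\C((1/t))$.

\begin{lemma}\label{sep}
Let $F(x,y)$ be squarefree, of degree at most $\Delta$ in each variable. Let $(x,y)$ and $(x,y')$ be distinct zeros of $F$ in $\C((1/t))^2$, with $\deg x=a>0$. Then $\deg(y-y')\ge-a\Delta^2$.
\end{lemma}

\begin{proof}
Factor $F(x(t),Y)=A\prod_{i=1}^n(Y-y_i)$. By Gauss's lemma, $\deg A+\sum_i(\deg y_i)^+\le a\Delta$. The discriminant $A^{2n-2}\prod_{i<j}(y_i-y_j)^2$ is a nonzero polynomial in $x$, so its degree is nonnegative. That degree is at most $2\deg(y-y')+(2n-2)a\Delta$.
\end{proof}

\begin{lemma}\label{step}
Let $C$ have size at most $\Delta$ and a branch of type $(a,b,\lambda)$ and contact $k>2d^3\Delta^3$. Then $\gcd(a,b)=1$, and $C\to\Phi(C)$ has degree at least $d$. The curve $\Phi(C)$ has size at most $\Delta$ and a branch of type $(a,b,\lambda^d)$ and contact $k/d$.
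\end{lemma}

\begin{proof}
Note that $a,b\le\Delta$. If $\zeta^a=\zeta^b=1$, then $x(\zeta t)=x(t)$ and $\deg(y(\zeta t)-y(t))\le b-k$. By Lemma~\ref{sep}, $y(\zeta t)=y(t)$. Since $x$ and $y$ generate the function field, $\zeta=1$. Thus $\gcd(a,b)=1$.

Let $(x_1,y_1)=\Phi(x,y)$ and $\zeta^d=1$. Then $x_1(\zeta t)=x_1(t)$, and
\[
\deg\bigl(y_1(\zeta t)-y_1(t)\bigr)\le bd-k<-ad(d\Delta)^2.
\]
As $\Phi(C)$ has size at most $d\Delta$, Lemma~\ref{sep} gives $y_1(\zeta t)=y_1(t)$. So $x_1$ and $y_1$ are series in $t_1=t^d$. Their degrees in $t_1$ are the coprime integers $a$ and $b$, so $1/t_1$ is a uniformizer on $\Phi(C)$. Hence $C\to\Phi(C)$ has ramification index $d$ at the branch, and the bound on the size follows from \eqref{push}. Finally, $\phi_g(y_1)=\lambda^dt_1^b(1+d\beta t_1^{-k/d}+\cdots)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{special}]
Let $C$ have a branch of type $(a,b,\lambda)$ and contact $k>k_1$. If $f$ and $g$ are exceptional, then $t\mapsto(\psi_f(t^a),\psi_g(\lambda t^b))$ parametrizes a toric curve $Z$ of size at most $2\Delta$. Lemma~\ref{sep}, applied to $C\cup Z$, gives $C=Z$.

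By symmetry we may now assume that $g$ is not exceptional. Translate so that $g$ has no term of degree $d-1$; then $\phi_g(z)=z+O(1/z)$. Let $r$ be the least integer with $d^r>2d\Delta^4$. Then $d^{2r+1}\le4d^5\Delta^8$, so
\begin{equation}\label{room}
k/(\Delta d^{2r+1})>2d^3\Delta^6 .
\end{equation}
By Lemma~\ref{step}, for $j\le2r+1$ the curve $C_j=\Phi^j(C)$ has size at most $\Delta$ and a branch of type $(a,b,\lambda^{d^j})$ and contact $k/d^j$.

\smallskip
\emph{An approximate rotation.} The branches of $C_0$ and $C_1$ are parametrized as $(x(t),y(t))$ and $(x(t),y'(t))$, with the same $x(t)=\psi_f(t^a)$. The point $(y(t),y'(t))$ lies on a plane curve $R$ of size at most $\Delta^2$, and
\[
\phi_g(y')/\phi_g(y)=\lambda^{d-1}\bigl(1+O(t^{-k/d})\bigr).
\]
The ramification index of this parametrization of $R$ is at most $b\le\Delta$. So, with respect to $(g,g)$, the curve $R$ has a branch of type $(b',b',\lambda^{d-1})$ and contact at least $k/(d\Delta)$.

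Let $R_j=(g,g)^j(R)$, and let $W_j$ be the normalization of this affine curve. By \eqref{room} we can apply Lemma~\ref{step}, with $\Delta^2$ in place of $\Delta$, to $R_0,\dots,R_{2r}$ in turn. It gives $b'=1$. For $j\le2r+1$, it also shows that $R_j$ has size at most $\Delta^2$ and a branch of type $(1,1,\lambda^{(d-1)d^j})$ and contact at least $2$, and that each of the finite maps $W_{j-1}\to W_j$ has degree at least $d$.

The curve $W_0$ has genus at most $(\Delta^2-1)^2$ and at most $2\Delta^2$ punctures. Its Euler characteristic is therefore at least $-2\Delta^4>-d^r$. By the Riemann--Hurwitz formula, $W_r$ and $W_{2r}$ have nonnegative Euler characteristic. So each is $\A^1$ or $\Gm$.

\smallskip
\emph{The curve $W_{2r}$ is $\A^1$.} If not, both curves are $\Gm$. In suitable coordinates the map between them is $z\mapsto z^e$ with $e\ge d^r$, and our branch is at $z=\infty$. Let $Y$ and $\widetilde Y$ be the first coordinate functions on $W_r$ and $W_{2r}$. Then $Y$ is a Laurent polynomial with exponents in $[1-\Delta^2,1]$. Since $\phi_g(Y(z))^{d^r}=\phi_g(\widetilde Y(z^e))$ is a series in $z^e$, after rescaling $z$ we have
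\[
\phi_g(Y(z))=z\bigl(1+O(z^{-e})\bigr).
\]
Hence $g(Y(z))-Y(z^d)=O(z^{d-e})$. This is a Laurent polynomial with exponents at least $d-d\Delta^2$, and $e>d\Delta^2$, so it vanishes. Thus $g$ is a finite quotient of a power map, and so it is exceptional \cite[\S3]{Mil}. This is a contradiction.

\smallskip
\emph{Conclusion.} It follows that $W_{2r}$ and $W_{2r+1}$ are affine lines on which both coordinates have degree one. Put $\omega=\lambda^{(d-1)d^{2r}}$. The contacts are at least $2$ and $\phi_g(z)=z+O(1/z)$, so $R_{2r}$ and $R_{2r+1}$ are the graphs of $\sigma(z)=\omega z$ and of $z\mapsto\omega^dz$. Therefore
\[
g(\omega z)=\omega^dg(z),\qquad\text{and so}\qquad\phi_g(\omega z)=\omega\phi_g(z).
\]
Since $g$ is not a monomial, $\omega$ is a root of unity of order at most $d$.

Both $C_{2r+1}$ and $(\id,\sigma)(C_{2r})$ have a branch of type $(a,b,\lambda^{d^{2r+1}})$ and contact at least $k/d^{2r+1}$. By \eqref{room} and Lemma~\ref{sep}, applied to their union, they are equal. Hence every $C_j$ with $j\ge2r$ has the form $(\id,\sigma^i)(C_{2r})$. The orbit of $C$ thus has at most $2r+d\le k_1$ elements.

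Finally, the condition on $\omega$ leaves finitely many types $(a,b,\lambda)$. By Lemma~\ref{sep} again, the type determines $C$.
\end{proof}

\section{Level sets of the Green function}\label{level}

Fix $f$ and a place $v$. Write $\rho=\rho_v(f)$, $\tau=\tau_v$, and $L=\sum_{f'(c)=0}G(c)$. The first lemma is a Riemann--Hurwitz formula in which wild ramification costs only $\tau$. The comparison of radii with derivatives in its proof is the one used in \cite{BIJL}.

\begin{lemma}\label{RH}
For every $t>0$,
\[
\Bigl|\int_t^{dt}N(u)\,du-\sum_{f'(c)=0}\max\{G(c),t\}\Bigr|\le\tau .
\]
Consequently $\rho/2-\tau\le L\le d\rho+\tau$. If $\rho\ge8\tau$, then $N(t)\ge\rho/(4dt)$ for all $t>0$.
\end{lemma}

\begin{proof}
Over $\C$, the Riemann--Hurwitz formula gives
\[
d\cdot N(dt)-N(t)=\#\{c\mid G(c)\le t\}
\]
outside a discrete set of $t>0$. So the integral and the sum have the same derivative. Both equal $(d-1)t$ for large $t$.

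Let $v$ be finite, and put $\Lambda(t)=\sum_B\mu(B)\log\rad B$, the sum being over the pieces of level $t$. As $t$ grows, $\log\rad B$ grows at the rate $1/\mu(B)$. Thus $\Lambda$ is continuous and piecewise linear with slope $N(t)$, and
\[
\int_t^{dt}N(u)\,du=\Lambda(dt)-\Lambda(t)=\sum_B\mu(B)\log\frac{\rad f(B)}{\rad B}.
\]
Suppose that $B$ has centre $z_0$ and radius $R$, and write $f(z_0+z)=\sum c_iz^i$. Then $\rad f(B)=\max_{i\ge1}|c_i|R^i$, while $R\sup_B|f'|=\max_{i\ge1}|ic_i|R^i$. So the last sum exceeds $\int\log|f'|\,d\mu_t$ by an amount in $[0,\tau]$. By \eqref{pot} this integral is $\log|d|+\sum_c\max\{G(c),t\}$, and $-\tau\le\log|d|\le0$. This proves the first assertion.

Letting $t$ decrease to $\rho$ gives $L\le d\rho+\tau$. If $\rho>0$, take $t=\rho/d$. Since $N\ge2$ below $\rho$, we get $(d-1)\rho/d\le L+\tau$, so $L\ge\rho/2-\tau$. Finally, for any $t>0$ we have $dt\,N(t)\ge L-\tau\ge\rho/2-2\tau$.
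\end{proof}

Summing the upper bound for $L$ over all places gives
\begin{equation}\label{crit}
1+\hc(f)\le3d\,(1+\rho(f)).
\end{equation}

The next result is a Schwarz lemma on the complement of $U_s$, with a gain when $\rho$ is large. The gain comes from a piece $B$ for which $k\mu(B)$ is not an integer. Widom \cite{Widom} found the same obstruction for extremal polynomials on disconnected sets.

\begin{prop}\label{schwarz}
Let $w=\delta z^{-k}+O(z^{-k-1})$ be a rational function, with $k\ge1$ and $\delta\ne0$. For $s\ge0$ put
\[
\eta=\int\log^+|w|\,d\mu_s+\sum_{w(\alpha)=\infty}(G(\alpha)-s)^+ .
\]
Then
\[
\log|\delta|\le(k+1)s+2\eta-\frac{\rho-8\tau}{64d^3k}.
\]
\end{prop}

\begin{proof}
Let $\nu=\ddc\log|w|$ on the affine line. It takes integer values and has total mass $-k$. Put $\theta=-\log|w|-k(G-s)$, and for $t\ge s$ consider the signed measure
\[
\omega_t=\theta\,\mu_t+(G-t)^+\nu .
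\]
By \eqref{pot}, its total mass is $Y:=ks-\log|\delta|$.

Write $w=H/S$ in lowest terms with $S$ monic. The function $(-\theta)^+$ is bounded near infinity, and
\[
(-\theta)^++\log|S|=\max\{\log|H|+k(G-s),\,\log|S|\}
\]
is subharmonic. By Lemma~\ref{mono}, the negative part of $\omega_t$ has mass at most $\eta$. So all values of $\omega_t$ lie in $[-\eta,Y+\eta]$. In particular
\begin{equation}\label{weak}
Y+2\eta\ge0 .
\end{equation}
If $B$ is a piece of level $t>s$, then \eqref{jensen}, applied to $\log|H|$ and $\log|S|$, reads
\[
(t-s)\bigl(\nu(B)+k\mu(B)\bigr)=\omega_s(B)-\omega_t(B).
\]
Since $\nu(B)$ is an integer, we obtain
\begin{equation}\label{flux}
Y+2\eta\ge(t-s)\operatorname{dist}\bigl(k\mu(B),\mathbb Z\bigr).
\end{equation}

Take $t=\rho/(8dk)$. If $\rho\le8\tau$ or $t\le s$, the proposition follows from \eqref{weak}. Otherwise $N(t)\ge2k$ by Lemma~\ref{RH}, so some piece $B$ of level $t$ has $k\mu(B)\le1/2$. Choose $j$ with $8dk\le d^j<8d^2k$. Then $d^jt\ge\rho$, so $f^j$ maps $B$ onto the whole of $U_{d^jt}$. Hence $\mu(B)\ge d^{-j}$, and $k\mu(B)\ge1/(8d^2)$. Now \eqref{flux} gives
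\[
Y+2\eta\ge\frac{t-s}{8d^2}\ge\frac{\rho}{64d^3k}-s.\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{proof}

We first bound the height of a plane curve from below, and then count its small points. For $\Phi=(f,g)$ we write $\bar\rho=\max\{\rho(f),\rho(g)\}$. The first step uses a congruence for power sums, in the spirit of Dobrowolski \cite{Dob}.

\begin{prop}\label{branch}
Let $C$ be a plane curve over $\Qbar$ of size at most $\Delta$. Suppose that $C$ has at least one branch, and that all its branches have contact at most $k_1$. Then $\hh_\Phi(C)\ge T^{-71}(1+\bar\rho)$.
\end{prop}

\begin{proof}
We may assume that $\bar\rho=\rho(f)$ and $f(0)=g(0)=0$. Write the equation of $C$ as $F=A(x)\prod_{i=1}^n(y-y_i)$ with $A$ monic, and put $h_v=h_v(F)$. Let $k_2=\Delta k_1$. Choose a prime $p$ and a power $D=d^r$ with
\[
k_2<p\le2k_2,\qquad512d^3\Delta k_2^2\le D\le512d^4\Delta k_2^2 .
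\]

\smallskip
\emph{A nonzero coefficient.} Choose a branch whose pole orders $(a,b)$ make $b/a$ maximal, and put
\[
u_i=\frac{g^r(y_i)^a}{f^r(x)^b}\qquad(1\le i\le n).
\]
Viewed as a Puiseux series in $1/x$, each $u_i$ has a finite limit $c_i\in\Qbar$ at infinity. We have $c_i\ne0$ exactly when $y_i$ belongs to a branch of maximal ratio. Say $c_1\ne0$.

On such a branch, $f^r(x)=\phi_f(x)^D(1+O(t^{-D}))$, and similarly for $g^r(y)$. Since $D>k_1$, the order of vanishing of $u_i^p-c_i^p$ in $1/t$ equals the contact. Therefore the rational function $\prod_i(c_1^p-u_i^p)$ vanishes at $x=\infty$, to an order at most $nk_1\le k_2$.

By Newton's identities, this function is a polynomial with constant coefficients in the first $n$ power sums of the $u_i^p$. These power sums cannot all be constant modulo $x^{-k_2-1}$. So for some $j$ with $1\le j\le\Delta$,
\[
w:=\sum_i\bigl(u_i^{pj}-c_i^{pj}\bigr)=\delta x^{-k}+\cdots,\qquad\delta\ne0,\quad1\le k\le k_2 .
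\]
Since $k<p$, we also have
\[
w':=\frac1p\Bigl(w-\Bigl(\sum_i(u_i^j-c_i^j)\Bigr)^p\Bigr)=\frac\delta p\,x^{-k}+\cdots .
\]
Both $w$ and $w'$ are forms of degree $pj$ in the $u_i$ and $c_i$ \emph{with integer coefficients}, symmetric in the $u_i$. We apply Proposition~\ref{schwarz}, for the polynomial $f$, to $w_v=w$ at the archimedean places and to $w_v=w'$ at the finite places. We take
\[
s=\Delta\sigma_v/D,\qquad\sigma_v=\rho_v(f)+\rho_v(g)+\kappa_v\log(8p\Delta^2).
\]

\smallskip
\emph{The local error.} Let $\Xi=\sum_i(aG_g(y_i)-bG_f)^+$. It tends to $D^{-1}\sum_i\log^+|c_i|$ at infinity. The function $\Xi+a\log|A|+nbG_f$ is \eqref{subh}, which is subharmonic. Lemma~\ref{mono} and \eqref{local} give $\int\Xi\,d\mu_t\le ah_v$ for all $t\ge0$. Taking $t=s$, and then letting $t\to\infty$, we get
\begin{equation}\label{Xi}
\int\Xi\,d\mu_s\le\Delta h_v,\qquad\log^+|c_i|\le D\Delta h_v .
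\end{equation}

Put $\varepsilon=\kappa_v/(2p\Delta^2)$. By \eqref{size} and its analogue at finite places, on the support of $\mu_s$ we have
\[
|f^r(x)|\ge(1-\varepsilon)e^{Ds},\qquad|g^r(y_i)|\le(1+\varepsilon)\exp\max\{DG_g(y_i),\sigma_v\}.
\]
As $a\sigma_v\le bDs$, it follows that $\log^+|u_i|\le D\,\Xi+3\Delta\varepsilon$ there. Also
\[
|w_v|\le(2\Delta)^{\kappa_v}\max_i\{|u_i|,|c_i|\}^{pj}.
\]
With \eqref{Xi}, this gives
\[
\int\log^+|w_v|\,d\mu_s\le2p\Delta^2Dh_v+\kappa_v(2+\log2\Delta).
\]

The poles of $w_v$ are zeros of $f^r$ or of $A$, and $G_f$ vanishes at the former. Since $w_v$ is symmetric in the $y_i$ and has degree at most $pjaD$ in each, $A^{pjaD}w_v$ has no poles outside the zeros of $f^r$. By \eqref{local}, the poles therefore contribute at most $p\Delta^2Dh_v$ to $\eta$. Altogether,
\[
\eta\le3p\Delta^2Dh_v+\kappa_v(2+\log2\Delta).
\]

\smallskip
\emph{The sum over all places.} By the product formula,
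\[
\sum_{v\mid\infty}n_v\log|\delta|_v+\sum_{v\nmid\infty}n_v\log|\delta/p|_v=\log p .
\]
So Proposition~\ref{schwarz} yields
\begin{multline*}
\log p\le\frac{2k_2\Delta}{D}\bigl(2\bar\rho+\log(8p\Delta^2)\bigr)+6p\Delta^2D\,\hh_\Phi(C)\\
+4+2\log2\Delta+\frac1{16}-\frac{\bar\rho}{64d^3k_2}.
\end{multline*}
By the choice of $D$, the first term on the right is at most $1+\bar\rho/(128d^3k_2)$. Since $p>2048\Delta^2$, we have $\log p>6.2+2\log2\Delta$. Hence
\[
6p\Delta^2D\,\hh_\Phi(C)\ge1+\frac{\bar\rho}{128d^3k_2}.
\]
It remains to note that
\[
128d^3k_2\cdot6p\Delta^2D\le2^{20}d^7\Delta^3k_2^4=2^{32}d^{39}\Delta^{67}\le T^{71}.\qedhere
\]
\end{proof}

\begin{thm}\label{gap}
Let $C$ be a plane curve over $\Qbar$ of size at most $\Delta$. If $C$ is not special, then $\hh_\Phi(C)\ge T^{-146}(1+\bar\rho)$.
\end{thm}

\begin{proof}
By Proposition~\ref{branch}, we may assume that $x$ and $y$ have no common pole on $C$.

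Suppose first that $f$ and $g$ are both conjugate to $X^d$, so that we may take $f=g=X^d$. The automorphism $(x,y)\mapsto(x,xy)$ of $\Gm^2$ preserves heights of curves and the property of being toric, and so does $(x,y)\mapsto(x,1/y)$. At a pole of $x$, one of $xy$ and $1/y$ has a pole. We can therefore replace $C$ by a non-toric curve of size at most $2\Delta$ that has a branch. Propositions~\ref{special} and~\ref{branch} give $\hh_\Phi(C)\ge(2T)^{-71}\ge T^{-142}$. This suffices, as $\bar\rho=0$.

In the remaining case we may assume that $f$ is not conjugate to $X^d$ and that $\bar\rho=\rho(f)$. Keep the notation of \eqref{Mdef}. The monic polynomial $A$ is not constant, because $x$ is finite at the poles of $y$. Consider the graph $y=A(x)$ under the map $(f,X^d)$. It has a single branch, of some contact $k$, and $A\circ f-A^d=O(x^{d\deg A-k})$, where $A^d$ is the ordinary power. If $k>d\Delta$, then $A\circ f=A^d$. The zeros of $A$ would then form a finite totally invariant set, and $f$ would be conjugate to $X^d$. So $k\le d\Delta$, and Proposition~\ref{branch} gives
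\begin{equation}\label{graph}
\sum_vn_v\int\log^+|A|_v\,d\mu_f\ge T^{-71}(1+\bar\rho).
\end{equation}

We now bound the left side in terms of $\hh_\Phi(C)$. The pairing
\[
(\alpha,\beta)=-\iint\log|z-z'|\,d\alpha(z)\,d\beta(z')
\]
is positive semidefinite on signed measures of mass zero whose total variation has continuous potentials \cite[Propositions 2.6 and 4.5]{FRL}. Let $n'=\deg_xF$, let $\alpha_v=\ddc M_v-n'\mu_f$, and let $E_v=(\alpha_v,\alpha_v)$.

Let $\overline M$ and $\overline L$ be the adelic line bundles on $\bP^1$ defined by the $M_v$ and by the $G_{f,v}$. Then $\overline L^2=0$ and $\overline M\cdot\overline L=\hh_\Phi(C)$. The $\overline M$-height of a point $x$ is the height $\hh_g$ of the nonzero polynomial $F(x,\cdot)$; for $x=\infty$ we take the coefficient of $x^{n'}$ in $F$. These heights are nonnegative, so $\overline M^2\ge0$ by Zhang's theorem on successive minima \cite[Theorem 1.10]{Zh95}. Therefore
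\[
\sum_vn_vE_v=-(\overline M-n'\overline L)^2\le2\Delta\,\hh_\Phi(C).
\]

Let $\chi$ be the indicator function of $\{M_v>h_v(F)\}$ minus its mean for $\mu_f$. Then $|\chi|\le1$ and
\[
\int(M_v-h_v(F))^+\,d\mu_f=-(\alpha_v,\chi\mu_f).
\]
Since $(\mu_f,\mu_f)=0$, our bound on the diameter of $U_{\rho_v}$ gives
\[
(\chi\mu_f,\chi\mu_f)\le2\iint\log^+|z-z'|\,d\mu_f\,d\mu_f\le2\bigl(\rho_v(f)+\kappa_v\log4\bigr).
\]
Now $\log^+|A|\le h_v(F)+(M_v-h_v(F))^+$. Apply the Cauchy--Schwarz inequality, first to the pairing and then to the sum over $v$. With $\xi=\hh_\Phi(C)/(1+\bar\rho)$, inequality \eqref{graph} gives
\[
T^{-71}\le\xi+\sqrt{6\Delta\xi}.
\]
If $\xi\le1$, the right side is at most $4\sqrt{\Delta\xi}$. Hence $\xi\ge T^{-142}/(16\Delta)\ge T^{-146}$.
\end{proof}

To pass from the height of a curve to its points we need a quantitative form of Zhang's inequality; compare \cite{DP,MY}. The following version for the Weil height is enough. Its proof follows the treatment of tori in \cite{DP,AD}.

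\begin{lemma}\label{interp}
Let $\{F=0\}$ be a plane curve of size $\ell$. If it has more than $4\ell^2$ algebraic points with $h(x)+h(y)\le H$, then $h(F)\le6\ell(H+1)$.
\end{lemma}

\begin{proof}
In the space of polynomials of degree less than $2\ell$ in each variable, let $W$ be the subspace of multiples of $F$. It has dimension at least $\ell^2$ and codimension at most $3\ell^2$. By B\'ezout's theorem on $\bP^1\times\bP^1$, it is cut out by evaluation at the given points.

We use the height of subspaces with $L^2$-norms at the archimedean places \cite[\S2.8]{BG}. Each evaluation vector has height at most $2\ell(H+1)$. By duality and Hadamard's inequality, $W$ has height at most $6\ell^3(H+1)$.

On the other hand, take the basis $x^iy^jF$ of $W$ in lexicographic order. At a finite place, the norm of its exterior product is the Gauss norm of $F$ to the power $\dim W$. At an archimedean place, the distance from a basis vector to the span of the earlier ones is $\|FQ\|_2$ for some $Q$ with leading coefficient $1$. This is at least the Mahler measure of $FQ$, hence at least that of $F$. So $W$ has height at least $\ell^2h(F)$.
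\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first reduce to the plane. Choose $i$ with $\hc(f_i)$ maximal. Exceptional polynomials have critical height zero, so we can take $f_i$ non-exceptional unless all the $f_j$ are exceptional. For $j\ne i$, let $C_j$ be the closure of the projection of $C$ to the coordinates $(x_i,x_j)$. We claim that some $C_j$ is not special.

Suppose that all are special. If $f_i$ is not exceptional, then all the $C_j$ are preperiodic by Proposition~\ref{special}. Each $\Phi^r(C)$ is a component, dominating the $x_i$-line, of the fibre product of the $r$-th images of the $C_j$. There are finitely many such components in all, so $C$ is preperiodic. If $f_i$ is exceptional, then all the $C_j$ are toric. The deck transformations $z\mapsto\beta/z$ of the $\pi_j$ permute the translates of subtori. So a component of $\pi^{-1}(C)$ satisfies a relation $z_i^{b_j}z_j^{a_j}=\text{constant}$ with $a_j\ne0$ for each $j$, and $C$ is toric. This proves the claim.

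We may thus assume that $C$ is a plane curve of size at most $\Delta$ that is not special, and that $f(0)=g(0)=0$. Put $\epsilon=\hh_\Phi(C)/(12\Delta)$. By Theorem~\ref{gap} and \eqref{crit},
\[
\epsilon\ge\frac{1+\max_i\hc(f_i)}{36\,T^{147}}\ge\frac{1+\max_i\hc(f_i)}{T^{160}}.
\]
Choose $D=d^r$ with $68\Delta T^{146}<D\le68T^{147}$. Let $C'=\Phi^r(C)$ have equation $F'$ and size $\ell\le D\Delta$, and put $c=\bar\rho+2$. By \eqref{compare}, a point of $C$ with $\hh_\Phi\le\epsilon$ is sent to a point of $C'$ with $h(x)+h(y)\le D\epsilon+2c$. Applying \eqref{compare} in \eqref{Mdef}, one variable at a time, we also get $\hh_\Phi(C')\le h(F')+2c\ell$.

Suppose that there are more than $4\ell^2$ such image points. Then \eqref{push} and Lemma~\ref{interp} give
\[
\frac D\Delta\,\hh_\Phi(C)\le\frac{\hh_\Phi(C')}{\ell}\le6D\epsilon+14c+6\le\frac{D}{2\Delta}\,\hh_\Phi(C)+34(1+\bar\rho).
\]
So $\hh_\Phi(C)\le68\Delta(1+\bar\rho)/D$, which contradicts Theorem~\ref{gap}.

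Each point of $C'$ has at most $D\Delta$ preimages on $C$. The number of points of $C$ with $\hh_\Phi\le\epsilon$ is therefore at most $4(D\Delta)^3\le2^{21}T^{444}\le T^{500}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{MM}]
Let $C$ have $N>T^{500}$ preperiodic points. Any constant coordinate is then preperiodic and may be dropped. If $C$ is toric, then all but at most two of its points come from the coset. So the coset contains a torsion point, and $C$ is preperiodic.

Suppose that $C$ is neither toric nor preperiodic. The reduction above gives a plane projection that is either non-preperiodic with one map non-exceptional, or non-toric with both maps exceptional. It suffices to show that this plane curve has at most $T^{465}$ preperiodic points, since each has at most $\Delta$ preimages on $C$.

Fix finitely many distinct preperiodic points on it, with equations expressing their preperiodicity. Along with these equations, we impose the following conditions: the polynomials have degree $d$; the curve is a plane curve of size at most $\Delta$ through the distinct points; it is not toric; and either both polynomials are exceptional, or the orbit of the curve has more than $k_1$ elements. These conditions are constructible over $\Q$, because toric curves of bounded size come from finitely many subtori. They have a complex solution, hence a solution over $\Qbar$. By Proposition~\ref{special}, that solution is not special. The proof of Theorem~\ref{main} bounds the number of points by $2^{21}T^{444}\le T^{465}$.
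\end{proof}

\begin{proof}[Proof of Corollary~\ref{subvar}]
We slice, as in \cite{DP,JY}. Choose coordinates that form a transcendence basis on $V$. Each remaining coordinate satisfies an irreducible relation with them, of degree at most $\Delta$. If all these hypersurfaces were preperiodic, then $V$ would be preperiodic, as in the proof of Theorem~\ref{main}. So we may replace $V$ by a non-preperiodic irreducible hypersurface $\{F=0\}$ that involves all its variables. There are at least two variables, and we still denote their number by $m$.

We claim that $\hh_\Phi(F)\ge T^{-146}$. No plane curve is toric here, so for $m=2$ this follows from Proposition~\ref{special} and Theorem~\ref{gap}.

For $m\ge3$ write $F=F(x,y,z)$ with $z\in\A^{m-2}$. The factors of $F$ over $\overline{\Q(z)}$ are conjugate over $\Qbar(z)$, so each involves both $x$ and $y$. There are finitely many special curves of size at most $\Delta$, and none of their equations divides $F$. Hence, for $z$ outside a proper closed subset, $F(\cdot,\cdot,z)$ is nonzero and has a factor defining a plane curve that is not special. For such algebraic $z$, its height is at least $T^{-146}$.

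Now let one variable of a polynomial run through distinct preperiodic points of the corresponding $f_i$. These points equidistribute at every place \cite{BR,FRL}, and the local heights are upper semicontinuous in that variable. At almost all places the local height of the polynomial is zero and those of its specializations are at most zero. So the limit superior of the heights of the specializations is at most the height of the polynomial. Specializing the coordinates of $z$ one at a time, away from the closed subset, proves the claim.

Finally, Zhang's inequality \cite[Theorem 1.10]{Zh95} says that the essential minimum of $\hh_\Phi$ on $\{F=0\}$ is at least $\hh_\Phi(F)/\sum_i\deg_{x_i}F$. This is greater than $m^{-1}T^{-160}$.
\end{proof}

We have not tried to optimize the exponents, and we do not determine their best values. The proof depends on the totally ramified fixed point at infinity. It leaves open whether the constants of \cite{JY,DM} for arbitrary rational maps can also be taken polynomial in $d$.

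\end{document}
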